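\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[english]{babel}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dimH}{\mathrm{dim}_\mathrm{H}\,}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\title{Diophantine approximation with large exponents\\ on fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K \subset \R^d$ be a missing digit set which has dimension larger than one and contains no line segment. We prove that for all large $v$, the points of $K$ that are approximable to order $v$ by arbitrary rational points form a set of Hausdorff dimension exactly $(\dimH K)/v$. This is the second term in the formula conjectured by Bugeaud and Durand. The result also holds for the Menger sponge. For the middle third Cantor set we get the upper bound $(1+o(1))/v$.
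\end{abstract}

\section{Introduction}

In \cite{FP}, F\"arm and Persson considered the points of the middle third Cantor set $K_{1/3}$ that are approximable to order $v$ by fractions with denominators $3^k$, and showed that they form a set with large intersections. Levesley, Salp and Velani \cite{LSV} had proved that this set has dimension $(\dimH K_{1/3})/v$. The underlying question of Mahler \cite{Mahler} allows all denominators, and concerns the sets
\[
  W(v) = \Bigl\{\, x \in \R^d : \Bigl| x - \frac{p}{q} \Bigr| < q^{-v} \text{ for infinitely many } (p,q) \in \Z^d \times \N \,\Bigr\}.
\]
Bugeaud and Durand \cite{BD} conjectured that for $v \geq 2$,
\begin{equation} \label{eq:BD}
  \dimH (K_{1/3} \cap W(v)) = \max \Bigl\{ \dimH K_{1/3} + \frac{2}{v} - 1,\ \frac{\dimH K_{1/3}}{v} \Bigr\}.
\end{equation}

The first term is now understood when $v$ is close to the Dirichlet exponent. Yu \cite{Yu} and Chow, Varj\'u and Yu \cite{CVY} treated sets with few missing digits. After the Khintchine theorem of B\'enard, He and Zhang \cite{BHZ}, Chen \cite{Chen} obtained the upper bound for self-similar sets on the line. He and Liao \cite{HL} then proved the corresponding equality for all strongly irreducible self-similar sets in $\R^d$ with the open set condition.

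The second term says that when $v$ is large, the powers of the base already give the full dimension, and all other denominators together add nothing. This does not seem to have been established in the literature for any missing digit set. The separation of rational numbers gives the upper bound $2 (\dimH K_{1/3})/v$, see \cite{PV}, and the counting estimates in the papers above lower the constant only slightly.

In this paper we prove that the second term is the exact dimension, for all large $v$, on every missing digit set which has dimension larger than one and contains no line segment. The simplest example is the Cantor dust $K_{1/3} \times K_{1/3}$. Segments are allowed if the dimension is large enough, as for the Menger sponge. We do not settle \eqref{eq:BD} for $K_{1/3}$ itself. There our method gives the upper bound $(1+o(1))/v$.

Section~\ref{sec:sets} contains the notation, and the theorems are stated in Section~\ref{sec:results}. Examples and consequences, including one for the classes of \cite{FP}, are in Section~\ref{sec:applications}. The proofs occupy Sections~\ref{sec:proof}--\ref{sec:extremal}.

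\section{Missing digit sets} \label{sec:sets}

Fix integers $b \geq 2$ and $d \geq 1$, and a set $D \subset \{0, \ldots, b-1\}^d$ with at least two elements. Let $\Sigma = D^\N$, let $\sigma$ be the shift, and put
\[
  \pi(\omega) = \sum_{j=1}^\infty \omega_j b^{-j}, \qquad K = \pi(\Sigma), \qquad K^* = K + \Z^d .
\]
We call $K$ a \emph{missing digit set}. Two numbers attached to $K$ will be used throughout:
\[
  \delta = \dimH K = \frac{\log \# D}{\log b}, \qquad
  m = \text{the largest dimension of a simplex in } K.
\]
Thus $m \leq \delta$, and $m = 0$ exactly when $K$ contains no line segment. By Baire's theorem, an affine subspace contained in $K^*$ has dimension at most $m$.

We use the supremum norm $|x|$, and $\|x\|$ is the distance from $x$ to the integer lattice. We write $e(\theta) = e^{2\pi i \theta}$ and $\hat\nu(\xi) = \int e(\xi \cdot y) \, \mathrm{d}\nu(y)$. The notations $X \ll Y$ and $X = O(Y)$ have their usual meaning.

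Give each cylinder of generation $j$ in $\Sigma$ the mass $b^{-\delta j}$, and let $\mu$ be the image of this measure under $\pi$. A ball of radius $r \leq 1$ centred in $K$ has $\mu$-measure comparable to $r^\delta$, and $K$ can be covered by $O(r^{-\delta})$ such balls. Since $b^j \pi(\omega) \equiv \pi(\sigma^j \omega)$ modulo $\Z^d$, we have
\begin{equation} \label{eq:invariance}
  \dist (b^j x, K^*) \leq b^j \dist (x, K^*), \qquad j \geq 0.
\end{equation}

For $v \geq 1$ and $q \in \N$, let
\[
  A_v(q) = \{\, x \in q^{-1}\Z^d / \Z^d : \dist(x, K^*) \leq q^{-v} \,\}, \qquad N_v(q) = \# A_v(q).
\]
Covering $K$ by balls of radius $1/q_0$, we see that if $q_0$ divides $q$, then
\begin{equation} \label{eq:coset}
  \text{each coset of } q_0^{-1}\Z^d/\Z^d \text{ contains } O(q_0^\delta) \text{ points of } A_v(q).
\end{equation}
In particular $N_v(q) \ll q^\delta$.

\section{Large exponents} \label{sec:results}

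The following theorem is the main result of the paper.

\begin{theorem} \label{the:main}
  Let $K \subset \R^d$ be a missing digit set with $\delta > m+1$. Then there is a number $v_0$ such that
  \[
    \dimH (K \cap W(v)) = \frac{\delta}{v} \qquad \text{for all } v \geq v_0.
  \]
\end{theorem}

With no assumption on $\delta$ and $m$, we have an asymptotic bound.

\begin{theorem} \label{the:asymptotic}
  For every missing digit set $K$,
  \[
    \limsup_{v \to \infty} \ v \, \dimH (K \cap W(v)) \leq \max \{\delta, m+1\}.
  \]
\end{theorem}

Both theorems come from counting rational points near $K$.

\begin{theorem} \label{the:count}
  Let $K$ be a missing digit set.
  \begin{itemize}
  \item[i)] For every $\varepsilon > 0$ there is a $v$ such that $\sum_{q \leq T} N_v(q) \ll T^{\max\{\delta, m+1\} + \varepsilon}$.
  \item[ii)] If $\delta > m+1$, then there is a $v_0$ such that $\sum_{q \leq T} N_{v_0}(q) \ll_\varepsilon T^{\delta + \varepsilon}$ for every $\varepsilon > 0$.
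  \end{itemize}
\end{theorem}

The essential point in ii) is that $v_0$ does not depend on $\varepsilon$. The exponent $\delta$ is optimal, since the single denominator $q = b^k - 1$ has $N_v(q) \gg q^\delta$.

The proof has two parts. If $N_v(q)$ is large, then by adding up elements of $A_v(q)$ we produce many fractions $p/q$ whose orbits under multiplication by $b$ are badly distributed. A moment estimate shows that this happens for few $q$. This proves i), but it loses a fixed power of $T$ for each fixed $v$. The loss matters only for those $q$ for which $N_v(q)$ is close to $q^\delta$, and in the second part we determine the arithmetic structure of these denominators. The proofs begin in Section~\ref{sec:proof}.

\section{Applications} \label{sec:applications}

\subsection{Cantor dust and the Menger sponge}

For $d \geq 2$, the product $K_{1/3}^d$ has $m = 0$ and $\delta > 1$. The Menger sponge has $\delta = \log 20/\log 3 > 2$. It has $m = 1$, since its projections to the three coordinate planes have zero area. So Theorem~\ref{the:main} applies to these sets.

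\begin{corollary}
  For all large $v$, the intersection of $W(v)$ with $K_{1/3} \times K_{1/3}$ has dimension $\frac{1}{v} \frac{\log 4}{\log 3}$, and its intersection with the Menger sponge has dimension $\frac{1}{v} \frac{\log 20}{\log 3}$.
\end{corollary}

We can also prescribe the exponent $v(x) = \sup \{\, v : x \in W(v) \,\}$ exactly.

\begin{corollary}
  If $\delta > m+1$, then $\dimH \{\, x \in K : v(x) = v \,\} = \delta/v$ for all $v > v_0$.
\end{corollary}

\begin{proof}
  The upper bound is immediate from Theorem~\ref{the:main}. By \eqref{eq:lower} below, $K \cap W(v)$ has infinite $\delta/v$-dimensional Hausdorff measure, while each of the sets $K \cap W(v + 1/k)$ has measure zero by Theorem~\ref{the:main}.
\end{proof}

\subsection{Large intersections}

For $F \subset \Sigma$, let $M_\infty^t(F)$ be the infimum of $\sum_i (\operatorname{diam} \pi(C_i))^t$ over all covers of $F$ by cylinders $C_i$. The class $\mathcal{G}^t(\Sigma)$ of \cite{FP} consists of the $G_\delta$-sets $F$ with $M_\infty^t (F \cap C) = M_\infty^t(C)$ for every cylinder $C$. By \cite[Theorem~1]{FP}, it is closed under countable intersections, and its members project to sets of dimension at least $t$. We can now find the critical index of $W(v)$ in this scale.

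\begin{corollary}
  Let $\delta > m+1$ and $v \geq v_0$. Then $\pi^{-1}(W(v))$ belongs to $\mathcal{G}^t(\Sigma)$ for every $0 < t < \delta/v$, and for no $t \in (\delta/v, \delta]$.
\end{corollary}

\begin{proof}
  The second statement follows from Theorem~\ref{the:main}. For the first we argue as in \cite[Theorem~3]{FP}. Fix $a \in D$, put $k' = \lceil v(k+1) \rceil$, and let $E_k$ be the set of $\omega$ with $\omega_j = a$ for $k < j \leq k'$. The point $\pi(\omega_1 \ldots \omega_k aa \ldots)$ has denominator $(b-1)b^k$, so the $G_\delta$-set $\pi^{-1}(W(v))$ contains $\limsup E_k$.

  Let $C$ be a cylinder of generation $g$, and let $k$ be so large that $\delta(k-g) \geq t(k'-g)$. The uniform probability measure on $C \cap E_k$ gives mass at most $b^{-t(j-g)}$ to each cylinder of generation $j$. Hence $M_\infty^t(C \cap E_k) = M_\infty^t(C)$. So every union $\bigcup_{k \geq k_0} E_k$ is in $\mathcal{G}^t(\Sigma)$, and so is their intersection.
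\end{proof}

\subsection{The Cantor set and the Sierpi\'nski sets}

\begin{corollary}
  As $v \to \infty$, we have $\dimH (K_{1/3} \cap W(v)) \leq (1+o(1))/v$. If $K$ is the Sierpi\'nski carpet, or the Sierpi\'nski gasket with vertices $(0,0)$, $(1,0)$ and $(0,1)$, then $\dimH (K \cap W(v)) = (2+o(1))/v$.
\end{corollary}

\begin{proof}
  The upper bounds are given by Theorem~\ref{the:asymptotic}. The carpet and the gasket contain $[0,1] \times \{0\}$, so the Jarn\'\i k--Besicovitch theorem gives the lower bound $2/v$.
\end{proof}

The last two examples show that the assumption in Theorem~\ref{the:main} cannot be weakened to $\delta > 1$.

\section{Proof of Theorems~\ref{the:main}, \ref{the:asymptotic} and \ref{the:count}} \label{sec:proof}

We start by reducing the dimension statements to the counting theorem.

\begin{proof}[Proof of Theorems~\ref{the:main} and \ref{the:asymptotic}]
  The set $K \cap W(v)$ is covered infinitely often by a family which contains $O(N_v(q))$ balls of radius $q^{-v}$ for each $q$. Hence $\sum_{q \leq T} N_v(q) \ll T^s$ implies $\dimH (K \cap W(v)) \leq s/v$. Since $N_v(q)$ is non-increasing in $v$, both upper bounds follow from Theorem~\ref{the:count}.

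  The lower bound is obtained as in \cite{LSV}. Applied to $K$, the mass transference principle \cite[Theorem~3]{BV} says the following. If $x_i \in K$, $r_i \to 0$ and $\mu (\limsup B(x_i, r_i)) = 1$, then $K \cap \limsup B(x_i, r_i^v)$ has infinite $\delta/v$-dimensional Hausdorff measure for every $v > 1$. Fix $a \in D$. The point $\pi(\omega_1 \ldots \omega_k aa \ldots)$ has denominator $q_k = (b-1)b^k$, and its distance to $\pi(\omega)$ is less than $1/q_k$ if $\omega_{k+1} = a$. For almost every $\omega$ this happens for infinitely many $k$. Therefore
  \begin{equation} \label{eq:lower}
    \mathcal{H}^{\delta/v} (K \cap W(v)) = \infty \qquad \text{for all } v > 1,
  \end{equation}
  which gives the lower bound.
\end{proof}

Theorem~\ref{the:count} rests on three propositions. Let $\mathcal{Q}_n$ be the set of integers $q$ with $b^{n-1} < q \leq b^n$. For $0 < \beta < 1$ and $J \in \N$, let
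\[
  F_\beta(q, J) = \Bigl\{\, \theta \in q^{-1}\Z/\Z : \Bigl| \frac{1}{J} \sum_{j=0}^{J-1} e(b^j \theta) \Bigr| \geq \beta \,\Bigr\}.
\]
This set contains $0$, so $1 \leq \# F_\beta(q,J) \leq q$.

\begin{proposition} \label{pro:growth}
  For every $\varepsilon > 0$ there is a $\beta \in (0,1)$ such that
  \[
    N_{2V+2}(q) \leq b^{(m+\varepsilon)n} \bigl( \# F_\beta(q, Vn) \bigr)^{\delta - m}
  \]
  for all large $n$, all $q \in \mathcal{Q}_n$ and all $V \in \N$.
\end{proposition}

\begin{proposition} \label{pro:moment}
  For every $\varepsilon > 0$ and $\beta \in (0,1)$ there is a $V \in \N$ such that
  \[
    \sum_{q \in \mathcal{Q}_n} \# F_\beta(q, Vn) \ll b^{(1+\varepsilon)n}.
  \]
\end{proposition}

\begin{proposition} \label{pro:extremal}
  Assume that $\delta > m$ and that $K$ is not contained in a hyperplane. For every $\varepsilon > 0$ there is a $\kappa > 0$ such that
  \[
    \# \{\, q \in \mathcal{Q}_n : \gcd(q,b) = 1,\ N_4(q) \geq b^{\delta n - \ell} \,\} \leq b^{(\frac{1}{\delta - m} + \varepsilon) \ell + o(n)}
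  \]
  as $n \to \infty$, uniformly for integers $\ell$ with $\sqrt{n} \leq \ell \leq \kappa n$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{the:count}]
  Given $\varepsilon > 0$, take $\beta$ from Proposition~\ref{pro:growth}, then $V$ from Proposition~\ref{pro:moment}, and put $v(\varepsilon) = 2V+2$. Since $1 \leq \# F_\beta(q,Vn) \leq b^n$,
  \[
    \sum_{q \in \mathcal{Q}_n} N_{v(\varepsilon)}(q) \leq b^{(m + \varepsilon + \max\{\delta-m-1, 0\})n} \sum_{q \in \mathcal{Q}_n} \# F_\beta(q,Vn) \ll b^{(\max\{\delta, m+1\} + 2\varepsilon) n}.
  \]
  This proves i).

  For ii), we may assume that $K$ is not contained in a hyperplane. Indeed, some coordinate projection maps the affine hull of $K$ bijectively onto a coordinate subspace. The image of $K$ is a missing digit set with the same $\delta$ and $m$. The projection is boundedly many to one on the points of $q^{-1}\Z^d$ within distance $1/q$ of $K$, so it suffices to treat the image.

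  Let $\alpha = 1/(\delta - m) < 1$, and take $\kappa$ from Proposition~\ref{pro:extremal} with $\varepsilon = 1 - \alpha$. Put $\varepsilon_1 = (1-\alpha)\kappa/2$ and $v_1 = v(\varepsilon_1) \geq 4$, with the corresponding $\beta$ and $V$. We split the $q \in \mathcal{Q}_n$ that are coprime to $b$ into two groups.

  If $N_{v_1}(q) < b^{\delta n - \lfloor \kappa n \rfloor}$, then Proposition~\ref{pro:growth} gives
  \[
    N_{v_1}(q) = N_{v_1}(q)^{1-\alpha} N_{v_1}(q)^\alpha \ll b^{(1-\alpha)(\delta-\kappa)n + \alpha(m+\varepsilon_1)n} \, \# F_\beta(q,Vn).
  \]
  Since $(1-\alpha)\delta + \alpha m + 1 = \delta$, Proposition~\ref{pro:moment} shows that these $q$ contribute $O(b^{\delta n})$ in total.

  For each remaining $q$, let $\ell \leq \kappa n$ be the least integer with $\ell \geq \sqrt n$ and $N_{v_1}(q) \geq b^{\delta n - \ell}$. Then $N_{v_1}(q) \ll b^{\delta n - \ell + \sqrt n}$, by minimality or by the bound $N_{v_1}(q) \ll q^\delta$. By Proposition~\ref{pro:extremal}, at most $b^{\ell + o(n)}$ denominators have a given $\ell$. So these $q$ contribute at most $b^{\delta n + o(n)}$. This proves ii), with $v_1$ in place of $v_0$, for the sum over $q$ coprime to $b$.

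  Put $v_0 = v_1 + \log_2 b$. Write an arbitrary $q$ as $q' q''$, where $q''$ is coprime to $b$ and $q'$ divides $b^j$ for some $j \leq \log_2 q$. By \eqref{eq:invariance}, multiplication by $b^j$ maps $A_{v_0}(q)$ into $A_{v_1}(q'')$. Its fibres lie in cosets of $(q')^{-1}\Z^d/\Z^d$, so $N_{v_0}(q) \ll (q')^\delta N_{v_1}(q'')$ by \eqref{eq:coset}. Hence
  \[
    \sum_{q \leq T} N_{v_0}(q) \ll_\varepsilon \sum_{q'} (q')^\delta (T/q')^{\delta + \varepsilon} \ll_\varepsilon T^{\delta + \varepsilon},
  \]
  where $q'$ runs over the integers all of whose prime factors divide $b$.
\end{proof}

\section{Proof of Propositions~\ref{pro:growth} and \ref{pro:moment}} \label{sec:growth}

Proposition~\ref{pro:growth} uses the fact that a sum of many independent copies of a random point fills out every scale at which the point fluctuates. For invariant measures this goes back to Lindenstrauss, Meiri and Peres \cite{LMP}. The use of the Berry--Esseen theorem scale by scale is taken from Hochman \cite{Hochman}, and the pruning of trees from Bourgain \cite{Bourgain}.

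The proposition is trivial if $m = d$, so we assume that $m < d$. We need two lemmata.

\begin{lemma} \label{lem:frequencies}
  There are a finite set $\Xi \subset \Z^d$ and a number $\beta_0 \in (0,1)$ with the following property. If $\nu$ is a probability measure on $\R^d/\Z^d$ supported within distance $\beta_0$ of $K^*$, then $|\hat\nu(\xi)| \geq \beta_0$ for $d-m$ linearly independent vectors $\xi \in \Xi$.
\end{lemma}

\begin{proof}
  Otherwise there are measures $\nu_k$, supported within distance $1/k$ of $K^*$, for which $\{\, \xi : |\xi| \leq k,\ |\hat\nu_k(\xi)| \geq 1/k \,\}$ has rank less than $d-m$. A weak limit point $\nu$ is supported on $K^*/\Z^d$, and $\{\, \xi : \hat\nu(\xi) \neq 0 \,\}$ has rank less than $d-m$. The measure $\nu$ is invariant under translation by any vector orthogonal to this set. Hence $K^*$ contains an affine subspace of dimension larger than $m$, which is impossible.
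\end{proof}

\begin{lemma} \label{lem:spread}
  Let $P \in \N$ and $0 < \rho < 1$. Let $U$ be a union of intervals $[i,i+1)$, $i \in \Z$, with at most $\rho P$ of them in each interval $[jP, (j+1)P)$, $j \in \Z$. Let $Z$ be a finite sum of independent random variables, each confined to an interval of length $R$, and assume that $\operatorname{Var} Z \geq P^2$. Then
  \[
    \Prob (\dist(Z,U) \leq 1) \ll_R \rho^{2/3}.
  \]
\end{lemma}

\begin{proof}
  Write $\operatorname{Var} Z = s^2$. By Chebyshev's inequality, $|Z - \E Z| \leq \rho^{-1/3} s$ outside an event of probability at most $\rho^{2/3}$. Since $s \geq P$, only $O(\rho^{2/3} s)$ of the unit intervals of $U$ are within distance $1$ of this range. By the Berry--Esseen theorem, $Z$ lies in any given interval of length $3$ with probability $O_R(1/s)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:growth}]
  We may assume that $\varepsilon < 1$. Let $\eta = \varepsilon/(4d)$, and let $R$ be the largest $\ell^1$-norm of a vector in $\Xi$. Let $P$ be a large power of $b$, depending only on $\varepsilon$ and $K$, and let $k$ be the least integer with $P^k \geq b^n$. The implied constants in this proof do not depend on $P$.

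  We regard $A = A_{2V+2}(q)$ as a subset of $[0,1)^d$, and may assume that it is non-empty. By a cube of level $i$ we mean a half-open $P$-adic cube of side $P^{-i}$. A cube of level $k$ contains at most one point of $A$. For large $n$ we have $q^{-4} \leq P^{-k}$, so each cube of level $i < k$ has $O(P^\delta)$ children that meet $A$.

  We first make the set regular. With respect to a subset of $A$, the \emph{type} of a cube of level $i$ is the set of $\xi \in \Xi$ such that
  \[
    |\xi \cdot (x - x')| \geq 3R P^{-i-1}
  \]
  for some points $x, x'$ of the subset in that cube. For $i = k-1, \ldots, 0$ in turn, keep only the cubes of level $i$ of one type, chosen to retain as many points as possible. A later step does not change the contents of a surviving cube of level $i$. We end with a set $A' \subset A$ such that $\# A' \geq 2^{-k \# \Xi} \# A$, and such that all cubes of level $i$ that meet $A'$ have the same type $\Xi_i$.

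  Let $X$ be the random point of $A'$ obtained by starting from $[0,1)^d$ and repeatedly choosing, uniformly, a child that meets $A'$. For $0 \leq j < Vn$, the point $b^j X$ is within distance $b^{-n}$ of $K^*$ by \eqref{eq:invariance}. By Lemma~\ref{lem:frequencies} and the pigeonhole principle, there are linearly independent $\xi_1, \ldots, \xi_{d-m} \in \Xi$ such that
  \[
    |\E \, e(b^j \xi_a \cdot X)| \geq \beta_0, \qquad a = 1, \ldots, d-m,
  \]
  for a proportion at least $(\#\Xi)^{-d}$ of these $j$.

  Let $I$ be the set of levels $i < k$ for which $\Xi_i$ contains some $\xi_a$. If $i \notin I$, then the points of $A'$ in a cube of level $i$ lie within distance $O(P^{-i-1})$ of an $m$-dimensional affine subspace, so they occupy $O(P^m)$ children. Therefore
  \begin{equation} \label{eq:tree}
    \# A \leq e^{O(k)} P^{mk + (\delta - m) \# I}.
  \end{equation}

  Put $r = P^{2d+4}$, take independent copies $X_{a,l}$ and $X'_{a,l}$ of $X$, and define
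  \[
    S = \sum_{a=1}^{d-m} \sum_{l=1}^r \xi_a \cdot (X_{a,l} - X'_{a,l}) \in q^{-1}\Z .
  \]
  The numbers $\E \, e(b^j S) = \prod_a |\E \, e(b^j \xi_a \cdot X)|^{2r}$ are non-negative, and their average over $0 \leq j < Vn$ is at least $2\beta$, where $\beta = \frac12 \beta_0^{2rd} (\#\Xi)^{-d}$. Note that $\beta$ does not depend on $n$, $q$ or $V$. Writing $F = F_\beta(q,Vn)$, we get
  \begin{equation} \label{eq:biased}
    \Prob (S \bmod 1 \in F) \geq \beta.
  \end{equation}

  We now show that this forces $F$ to be large. Regard $F$ as a subset of $[0,1)$. For $i \geq 1$, let $U_i$ be the union of those $P$-adic intervals of level $i$ that meet $F$ and contain a proportion at least $P^{-1+\eta}$ of the points of $F$ in their parent. Extend $U_i$ periodically to $\R$. Each parent contains at most $P^{1-\eta}$ such intervals.

  Let $\mathcal{F}_i$ be the $\sigma$-algebra generated by the cubes of level $i$ containing the points $X_{a,l}$ and $X'_{a,l}$. Let $i \in I \setminus \{0\}$ and $\xi_a \in \Xi_i$. Given $\mathcal{F}_i$, the terms of $P^i S$ are independent, and each is confined to an interval of length $R$. The cube containing $X_{a,l}$ has two children, each of conditional probability at least $P^{-d}$, on which the values of $\xi_a \cdot x$ differ by at least $P^{-i-1}$. So the conditional variance of $P^i S$ is at least $r P^{-2d-2} = P^2$. Lemma~\ref{lem:spread} with $\rho = P^{-\eta}$ gives
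  \begin{equation} \label{eq:conditional}
    \Prob \bigl( \dist(S, U_i) \leq P^{-i} \mid \mathcal{F}_i \bigr) \leq \eta/2,
  \end{equation}
  provided that $P$ is large.

  Choose $w \in \N$ with $P^w \geq 4rdR$. There is an $\mathcal{F}_{i+w}$-measurable variable $S_i$ with $|S - S_i| \leq P^{-i}/2$. Let $\chi_i$ be the indicator of the event $\dist(S_i, U_i) \leq P^{-i}/2$. Then $\chi_i = 1$ if $S \in U_i$, and $\E(\chi_i \mid \mathcal{F}_i) \leq \eta/2$ by \eqref{eq:conditional}. The variables $\chi_i - \E(\chi_i \mid \mathcal{F}_i)$ are bounded by $1$, and they are uncorrelated when the indices differ by at least $w$. By Chebyshev's inequality,
  \[
    \Prob \Bigl( \sum_{i \in I \setminus \{0\}} \chi_i > \eta k \Bigr) \leq \frac{8w}{\eta^2 k},
  \]
  which is less than $\beta$ for large $n$.

  By \eqref{eq:biased}, some $\theta \in F$ therefore belongs to $U_i$ for at most $\eta k$ levels $i \in I \setminus \{0\}$. Follow the $P$-adic intervals containing $\theta$. At each of the other levels in $I \setminus \{0\}$, the number of points of $F$ in the interval drops by a factor of at least $P^{1-\eta}$. Hence
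  \[
    \# F \geq P^{(1-\eta)(\# I - 1 - \eta k)} \geq P^{\# I - 1 - 2\eta k}.
  \]
  Together with \eqref{eq:tree}, this gives $\# A \leq e^{O(k)} P^{d + (m + \varepsilon/2)k} (\# F)^{\delta - m}$. Since $P^k < P b^n$, the proposition follows when first $P$ and then $n$ is large.
\end{proof}

In the next proof the sum over $q$ is handled by the divisor bound, as in \cite{Yu} and \cite{CVY}. Here it is applied to a high moment of a lacunary sum.

\begin{proof}[Proof of Proposition~\ref{pro:moment}]
  Choose $c > 0$ with $\beta^{-2c} \leq b^{\varepsilon/2}$, and put $k = \lceil cn \rceil$ and $J = Vn$. Let $Y = \sum_{l=1}^k (b^{j_l} - b^{j'_l})$, where the $j_l$ and $j'_l$ are independent and uniformly distributed in $\{0, \ldots, J-1\}$. By orthogonality,
  \[
    \beta^{2k} \, \# F_\beta(q,J) \leq \sum_{\theta \in q^{-1}\Z/\Z} \Bigl| \frac{1}{J} \sum_{j<J} e(b^j\theta) \Bigr|^{2k} = q \, \Prob (q \text{ divides } Y).
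  \]
  For lacunary sums one has $\| \sum_{j<J} e(b^j \theta) \|_{L^p[0,1]} \ll \sqrt{pJ}$, uniformly in $p \geq 2$ and $J$, see \cite{Rudin}. Taking $p = 2k$, we get $\Prob(Y = 0) \leq (Ck/J)^k$ with a constant $C$. We fix $V$ so large that this is at most $b^{-n}$ for large $n$. If $Y \neq 0$, then $Y$ has $O(b^{\varepsilon n/2})$ divisors, because $|Y| \leq k b^{Vn}$. Summing over $q$ gives
  \[
    \beta^{2k} \sum_{q \in \mathcal{Q}_n} \# F_\beta(q,J) \ll b^{2n} b^{-n} + b^n b^{\varepsilon n/2},
  \]
  and $\beta^{-2k} \ll b^{\varepsilon n/2}$.
\end{proof}

\section{Proof of Proposition~\ref{pro:extremal}} \label{sec:extremal}

In this section $K$ is not contained in a hyperplane and $\delta > m$. Then $K$ is not the whole cube, so
\[
  \gamma = \frac{d - \delta}{2} > 0.
\]
The denominators to keep in mind are $q = (b^a - 1) q_1$ with $q_1$ small. We will show that every $q$ counted in the proposition factors as $q_0 q_1$, where $q_0$ has few possible values and $q_1$ is at most about $b^{\ell/(\delta-m)}$. We first prove four lemmata.

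For a real number or vector $\theta$, put
\[
  \Delta_L(\theta) = \# \{\, 0 \leq j < L : \| b^j \theta \| \geq b^{-2} \,\}.
\]
The first lemma is the classical counting argument of Erd\H{o}s and Kahane. For this argument, and for the relation between digit changes and the size of $\hat\mu$, see also \cite{CY}.

\begin{lemma} \label{lem:few}
  For every $\eta > 0$ there is an $\eta' > 0$ such that, for large $L$, the set $\{\, \theta \in \R/\Z : \Delta_L(\theta) \leq \eta' L \,\}$ is covered by at most $b^{\eta L}$ intervals of length $b^{-L}$.
\end{lemma}

\begin{proof}
  If $\|b^j \theta\| < b^{-2}$, then the base $b$ digits of $\theta$ in positions $j+1$ and $j+2$ are equal. So there are at most $b \sum_{i \leq \eta' L} \binom{L}{i} b^i$ possibilities for the first $L$ digits.
\end{proof}

For $z \in \R$, $\tau \in \R^d$ and $\lambda \in \N$, comparison with the Fej\'er kernel gives the standard inequality
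\begin{equation} \label{eq:fejer}
  \mu \{\, y : \| zy + \tau \| \leq 2 b^{-\lambda} \,\} \ll b^{-d\lambda} \sum_{k \in \Z^d,\ |k| \leq b^\lambda} |\hat\mu(zk)|.
\end{equation}
We say that $z$ is \emph{$\lambda$-resonant} if the sum on the right is at least $b^{\gamma\lambda}$. The next lemma says that resonant numbers have short descriptions, however large they are.

\begin{lemma} \label{lem:resonant}
  There is an integer $t_0$ such that the following holds for large $\lambda$. If $|z| \geq 1$ and $z$ is $\lambda$-resonant, then an integer nearest to $z$ is a sum of at most $t_0$ terms $s b^a$. Here the exponents $a$ are distinct integers with $1 \leq b^a \leq |z| b^{6\lambda}$, and each $s$ is a fraction whose numerator and denominator have absolute value at most $b^{5\lambda}$.
\end{lemma}

\begin{proof}
  We have $\hat\mu(\xi) = \prod_{j \geq 1} \phi(b^{-j}\xi)$, where $\phi(\xi) = (\# D)^{-1} \sum_{a \in D} e(a \cdot \xi)$. The group generated by $D - D$ has finite index $E$ in $\Z^d$, and $|\phi(\xi)| = 1$ implies $E\xi \in \Z^d$. By compactness, $|\phi(\xi)|$ is bounded away from $1$ when $\|E\xi\| \geq b^{-2}$.

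  Since $z$ is resonant, at least $b^{\gamma\lambda}/2$ vectors $k$ with $|k| \leq b^\lambda$ satisfy $|\hat\mu(zk)| \geq b^{-d\lambda}$. For each of them, $\|Ezkb^{-j}\| \geq b^{-2}$ holds for only $O(\lambda)$ indices $j \geq 1$. Taking a suitable coordinate of the vectors $Ek$, we get a set $H$ of at least $b^{\gamma\lambda/d}/2$ integers of absolute value at most $Eb^\lambda$, such that
  \[
    \sum_{i \geq 6} \Delta_{6\lambda} (h \theta_i) \ll \lambda \quad \text{for all } h \in H, \qquad \text{where } \theta_i = z b^{-i\lambda}.
  \]

  Take $\eta'$ from Lemma~\ref{lem:few} with $\eta = \gamma/(12d)$. Each $h \in H$ has $\Delta_{6\lambda}(h\theta_i) > 6\eta'\lambda$ for only $O(1)$ indices $i \geq 6$. So for all but $O(1)$ such indices, at least half of the $h \in H$ satisfy $\Delta_{6\lambda}(h\theta_i) \leq 6\eta'\lambda$. Modulo $1$, the corresponding points $h\theta_i$ lie in at most $b^{\gamma\lambda/(2d)}$ intervals of length $b^{-6\lambda}$, and two of them share an interval. Subtracting these, we find a fraction $s_i$ with denominator at most $b^{2\lambda}$ such that
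  \begin{equation} \label{eq:good}
    |\theta_i - s_i| \leq b^{-6\lambda}.
  \end{equation}
  When $|\theta_i| \leq b^{-6\lambda}$ we take $s_i = 0$. For the $O(1)$ remaining indices $i \geq 0$, which include $i = 0$, we let $s_i$ be an integer nearest to $\theta_i$. Then
  \[
    s_0 = \sum_{i \geq 0} (s_i - b^\lambda s_{i+1}) \, b^{i\lambda}.
  \]
  Each coefficient has denominator at most $b^{4\lambda}$ and absolute value at most $b^\lambda$, and it vanishes if $b^{i\lambda} \geq |z| b^{6\lambda}$. If \eqref{eq:good} holds for both $i$ and $i+1$, then the coefficient has absolute value less than $b^{-4\lambda}$, so it vanishes. Only $O(1)$ terms remain.
\end{proof}

The set $G = \{\, h \in \R^d : K^* + h = K^* \,\}$ is a closed subgroup containing $\Z^d$. Hence $G = \{\, h : \Psi h \in \Z^{d'} \,\}$ for an integer $d' \times d$ matrix $\Psi$ of rank $d'$. As $K^*$ contains a translate of the kernel of $\Psi$, we have $d - d' \leq m$.

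\begin{lemma} \label{lem:translate}
  There is a $c > 0$ such that for all $h \in \R^d$ and $L \in \N$,
  \[
    \mu \{\, y : \dist(y+h, K^*) \leq 3b^{-L} \,\} \ll e^{-c \Delta_L(\Psi h)}.
  \]
\end{lemma}

\begin{proof}
  An isometry of a compact metric space into itself is onto, so $K + h' \subset K^*$ implies $h' \in G$. By compactness there is an $s$ with the following property. Whenever $\|\Psi h'\| \geq b^{-2}$, there is a cylinder of generation $s$ on which $\dist(\pi(\omega) + h', K^*) > 3b^{-s}$.

  If $\dist(\pi(\omega)+h, K^*) \leq 3b^{-L}$, then $\dist(\pi(\sigma^j\omega) + b^j h, K^*) \leq 3b^{-s}$ for $0 \leq j \leq L-s$. So each such $j$ with $\|b^j \Psi h\| \geq b^{-2}$ forbids one word in the positions $j+1, \ldots, j+s$ of $\omega$. We can select at least $\Delta_L(\Psi h)/s - 1$ disjoint blocks of this kind, and the lemma follows by independence.
\end{proof}

Consider integers $c_0, \ldots, c_t$ with
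\begin{equation} \label{eq:coefficients}
  1 \leq t < t_0, \qquad b^{L-1} < |c_i| \leq b^L.
\end{equation}
For $u \in \Z^d$, let $p(u)$ be the probability that
\begin{equation} \label{eq:event}
  \dist \Bigl( \frac{u - c_1 y_1 - \cdots - c_t y_t}{c_0}, K \Bigr) \leq b^{-3L},
\end{equation}
when $y_1, \ldots, y_t$ are independent with law $\mu$. Given $\zeta > 0$, we call $u$ \emph{heavy} if $p(u) \geq b^{-\zeta L}$.

\begin{lemma} \label{lem:heavy}
  For every $\eta > 0$ there is a $\zeta > 0$, and for every large $L$ a set $\mathcal{R}_L$ of at most $b^{\eta L}$ rational numbers, such that the following holds whenever \eqref{eq:coefficients} is satisfied.
  \begin{itemize}
  \item[i)] If some $u$ is heavy, then $c_i/c_0 \in \mathcal{R}_L$ for $i = 1, \ldots, t$.
  \item[ii)] The vector $\Psi u$ takes at most $b^{\eta L}$ values as $u$ runs over the heavy vectors.
  \end{itemize}
\end{lemma}

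\begin{proof}
  Put $\lambda = \lceil 2\zeta L/\gamma \rceil$, with $\zeta$ so small that $\lambda \leq L/2$. Let $\mathcal{R}_L$ be the set of fractions $r$ with denominator at most $b^L$ and $1/b \leq |r| \leq b$, such that $z = b^{3L-\lambda} r$ is $\lambda$-resonant. Different $r$ give numbers $z$ at distance at least $b^{L/2}$. By Lemma~\ref{lem:resonant}, $\# \mathcal{R}_L \leq b^{11 t_0 \lambda}$ for large $L$, and this is at most $b^{\eta L}$ if $\zeta$ is small.

  Suppose that $u$ is heavy, and put $z = b^{3L-\lambda} c_i/c_0$. Fix suitable values of all variables in \eqref{eq:event} except $y_i$, and apply \eqref{eq:invariance}. We get a $\tau \in \R^d$ with
  \[
    \mu \{\, y : \dist(\tau - zy, K^*) \leq b^{-\lambda} \,\} \geq b^{-\zeta L}.
  \]
  Cover $K$ by $O(b^{\delta\lambda})$ balls of radius $b^{-\lambda}$. It follows that the sum in \eqref{eq:fejer} is $\gg b^{2\gamma\lambda - \zeta L} \geq b^{\gamma\lambda + \zeta L}$. So $z$ is $\lambda$-resonant for large $L$, and i) is proved.

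  For ii), let $u_1, \ldots, u_H$ be heavy vectors with distinct images under $\Psi$. Let $\nu$ be the law of $\sum_{i \geq 1} c_i y_i / c_0$. Conditioning on $y_2, \ldots, y_t$, we see that every ball of radius $r$ has $\nu$-measure $O(r^\delta)$. The sets
  \[
    E_a = \{\, w : \dist(u_a/c_0 - w, K) \leq b^{-L} \,\}
  \]
  satisfy $\nu(E_a) \geq b^{-\zeta L}$, so $\sum_{a,a'} \nu(E_a \cap E_{a'}) \geq H^2 b^{-2\zeta L}$ by the Cauchy--Schwarz inequality. We can therefore fix $a$ such that $\nu(E_a \cap E_{a'}) \geq b^{-2\zeta L}/2$ for at least $H b^{-2\zeta L}/2$ indices $a'$.

  For such an $a'$, put $h = (u_{a'} - u_a)/c_0$. If $w \in E_a \cap E_{a'}$, then $u_a/c_0 - w$ is within distance $b^{-L}$ of $\pi(C)$ for some cylinder $C$ of generation $L$, and $\dist(y+h, K) \leq 3b^{-L}$ for all $y \in \pi(C)$. In particular $|h| \ll 1$. Each cylinder $C$ has mass $b^{-\delta L}$, and accounts for a set of $w$ of $\nu$-measure $O(b^{-\delta L})$. Hence
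  \[
    \mu \{\, y : \dist(y+h, K) \leq 3b^{-L} \,\} \gg b^{-2\zeta L},
  \]
  and Lemma~\ref{lem:translate} gives $\Delta_L(\Psi h) \ll \zeta L$ for large $L$, with a constant depending only on $K$.

  If $\zeta$ is small, Lemma~\ref{lem:few} applied to each coordinate places $\Psi h$, modulo $\Z^{d'}$, in a fixed family of at most $b^{\eta L/2}$ cubes of side $b^{-L}$. The points $\Psi h$ are bounded, and they are $b^{-L}$-separated because they are distinct points of $c_0^{-1}\Z^{d'}$. Thus $H b^{-2\zeta L} \ll b^{\eta L/2}$, which proves ii) if $\zeta < \eta/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:extremal}]
  Let $q \in \mathcal{Q}_n$ be coprime to $b$, with $N_4(q) \geq b^{\delta n - \ell}$. We take $\kappa$ small, as specified below, and $n$ large. For each $x \in A_4(q)$, fix $\omega(x) \in \Sigma$ with $\|x - \pi(\omega(x))\| \leq q^{-4}$.

  \emph{Step 1: a multiple of $q$ with few terms.} Put $\lambda = \lceil 2\ell/\gamma \rceil$, which is at most $n$ if $\kappa$ is small. The cylinders of generation $n + \lambda$ containing the sequences $\omega(x)$ are distinct, and $\|q\pi(\omega)\| \leq 2b^{-\lambda}$ on each of them. Their total mass is at least $b^{-\ell - \delta\lambda}$. So for $z = q$, the sum in \eqref{eq:fejer} is $\gg b^{2\gamma\lambda - \ell} \geq b^{\gamma\lambda + \ell}$, and $q$ is $\lambda$-resonant. Applying Lemma~\ref{lem:resonant} and clearing denominators, we get
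  \begin{equation} \label{eq:sparse}
    hq = \sum_i c_i b^{a_i}, \qquad 1 \leq h \leq b^{\Lambda\ell}, \qquad 0 < |c_i| \leq b^{\Lambda\ell}.
  \end{equation}
  Here $h$ and the $c_i$ are integers, there are at most $t_0$ terms, the exponents $a_i \geq 0$ are distinct, and $\Lambda$ is an integer depending only on $K$.

  We next separate the exponents, at the price of increasing $\Lambda$. For each $\Lambda \in \N$, define $\eta(\Lambda)$ by
  \begin{equation} \label{eq:eta}
    \Bigl( t_0 + \frac{1}{\delta - m} \Bigr) \Lambda \, \eta(\Lambda) = \varepsilon .
  \end{equation}
  Let $\zeta(\Lambda)$ be the number given by Lemma~\ref{lem:heavy} for $\eta(\Lambda)$, and let $M(\Lambda) = \lceil (3d+2)/\zeta(\Lambda) \rceil$. If two consecutive exponents in \eqref{eq:sparse} differ by less than $(4M(\Lambda)+1)\Lambda\ell$, we merge the two terms into one with the smaller exponent, and discard it if it is zero. Then \eqref{eq:sparse} holds with $\Lambda$ replaced by $(4M(\Lambda)+3)\Lambda$. The process stops after fewer than $t_0$ steps. So the final value of $\Lambda$ belongs to a finite list that depends only on $K$ and $\varepsilon$.

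  Let $\eta$, $\zeta$ and $M$ correspond to the final $\Lambda$, and put $L = \Lambda\ell$. We choose $\kappa$ so small that $10ML \leq n$ for every $\Lambda$ in the list. From now on, implied constants may depend on $\varepsilon$.

  Multiply \eqref{eq:sparse} by $b^L$, and move a power of $b$ between $1$ and $b^L$ into each coefficient. After relabelling, we obtain
  \[
    Q = hq b^L = \sum_{i=0}^t c_i b^{a_i}, \qquad b^{L-1} < |c_i| \leq b^L, \qquad a_i - a_{i+1} \geq 4ML, \qquad a_t \geq 0.
  \]
  If $t = 0$, then $q$ would divide $c_0$, since it is coprime to $b$. This is impossible as $q > b^L$, so \eqref{eq:coefficients} holds. The term $i = 0$ dominates the sum, and $q b^L \leq Q \leq b^{n+2L}$. Hence
  \begin{equation} \label{eq:a0}
    q \ll b^{a_0} \leq b^{n+2L}.
  \end{equation}
  Put
  \[
    g = \gcd(c_0, \ldots, c_t), \qquad Q_0 = Q/g, \qquad q_0 = \gcd(q, Q_0), \qquad q_1 = q/q_0.
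  \]

  \emph{Step 2: most points give a heavy vector.} For $x \in A_4(q)$ and $0 \leq j \leq M$, put $y_{i,j} = \pi(\sigma^{a_i + 4Lj} \omega(x)) \in K$. Then
  \[
    \sum_{i=0}^t \frac{c_i}{g} y_{i,j} \equiv b^{4Lj} Q_0 \pi(\omega(x)) \pmod{\Z^d}.
  \]
  We have $Qx \equiv 0$ and $b^{4ML} Q q^{-4} \leq b^{-n}$. So there is a vector $u_j = u_j(x) \in \Z^d$ with
  \begin{equation} \label{eq:state}
    \Bigl| \sum_{i=0}^t c_i y_{i,j} - u_j \Bigr| \leq b^{-n}.
  \end{equation}
  Moreover,
  \begin{equation} \label{eq:class}
    b^{4Lj} Q_0 x \equiv u_j/g \pmod{\Z^d},
  \end{equation}
  because both sides lie in $g^{-1}\Z^d/\Z^d$ and their distance is at most $2b^{-n} < 1/g$.

  Call $x$ \emph{light} if none of $u_0, \ldots, u_{M-1}$ is heavy. We count the words formed by the first $a_0$ digits of $\omega(x)$ for light $x$. By \eqref{eq:a0}, each word comes from $O(1)$ points $x$.

  Let $B_{i,j}$ be the block of $4L$ digits of $\omega(x)$ that follows position $a_i + 4Lj$. For $1 \leq i \leq t$ and $0 \leq j < M$, these blocks occupy disjoint sets of positions among the first $a_0$. There are $b^{\delta(a_0 - 4MLt)}$ choices for the other digits, and $O(b^{dL})$ choices for $u_0$.

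  Suppose that $u_j$ is given and is not heavy. By \eqref{eq:state}, the inequality \eqref{eq:event} with $u = u_j$ holds on the whole product of the cylinders defined by $B_{1,j}, \ldots, B_{t,j}$. So there are at most $b^{4Lt\delta - \zeta L}$ choices for these $t$ blocks. Once they are chosen, \eqref{eq:state} determines $y_{0,j}$ up to $O(b^{-4L})$, which leaves $O(1)$ choices for $B_{0,j}$. The integer vector $w_i = b^{4L} y_{i,j} - y_{i,j+1}$ depends only on $B_{i,j}$, and \eqref{eq:state} shows that
  \[
    u_{j+1} = b^{4L} u_j - \sum_{i=0}^t c_i w_i .
  \]
  Thus $u_{j+1}$ is determined, and we can continue.

  Multiplying the numbers of choices and using \eqref{eq:a0}, we find that the number of light points is
  \[
    \ll b^{dL + \delta a_0 - \zeta ML} \leq b^{\delta n + (3d - \zeta M)L} \leq b^{\delta n - 2L}.
  \]
  Since $L \geq \ell \geq \sqrt n$, at least $b^{\delta n - \ell}/2$ points of $A_4(q)$ are not light. In particular, a heavy vector exists.

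  \emph{Step 3: the factor $q_1$ is small.} Multiplication by $b$ is invertible on points with denominator $q$. So by \eqref{eq:class} and part ii) of Lemma~\ref{lem:heavy}, $\Psi Q_0 x$ takes at most $M b^{\eta L}$ values modulo $\Z^{d'}$ on the points $x$ that are not light.

  The point $Q_0 x$ belongs to $q_1^{-1}\Z^d/\Z^d$. By the Smith normal form, the kernel of $\Psi$ on this group has $O(q_1^{d-d'}) = O(q_1^m)$ elements. Finally, the fibres of $x \mapsto Q_0 x$ on $q^{-1}\Z^d/\Z^d$ are cosets of $q_0^{-1}\Z^d/\Z^d$, and by \eqref{eq:coset} each contains $O(q_0^\delta)$ points of $A_4(q)$. Hence
  \[
    b^{\delta n - \ell} \ll b^{\eta L} q_1^m q_0^\delta \leq b^{\eta L + \delta n} q_1^{m - \delta},
  \]
  that is,
  \begin{equation} \label{eq:q1}
    q_1 \ll b^{(\ell + \eta L)/(\delta - m)}.
  \end{equation}

  \emph{Step 4: counting the denominators.} Fix $\Lambda$ in the finite list. There are $n^{O(1)}$ choices for $t$ and the exponents $a_i$. By part i) of Lemma~\ref{lem:heavy}, there are at most $b^{t_0 \eta L}$ choices for the ratios $c_i/c_0$. These ratios determine the primitive vector $(c_i/g)_{i=0}^t$ up to sign, so the choices made determine $Q_0$. The factor $q_0$ divides $Q_0$, and $1 \leq Q_0 \leq b^{2n}$, so it has $b^{o(n)}$ possible values by the divisor bound. With \eqref{eq:q1} and \eqref{eq:eta}, the number of possible $q = q_0 q_1$ is therefore at most
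  \[
    b^{t_0 \eta L + (\ell + \eta L)/(\delta - m) + o(n)} = b^{(\frac{1}{\delta - m} + \varepsilon)\ell + o(n)}.
  \]
  Summing over $\Lambda$ proves Proposition~\ref{pro:extremal}, and completes the proof of Theorem~\ref{the:main}.
\end{proof}

\end{document}
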